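\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mx}{\mathbf{x}}
\newcommand{\my}{\mathbf{y}}
\newcommand{\mv}{\mathbf{v}}
\newcommand{\mw}{\mathbf{w}}
\newcommand{\mo}{\mathbf{0}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\trho}{\tilde\rho}
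\newcommand{\hrho}{\hat\rho}
\newcommand{\Gam}{\operatorname{Gamma}}

\begin{document}

\title{The Martin boundary of the O'Connell-Yor polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ratios of O'Connell-Yor partition functions are known to converge almost surely in any one fixed direction. We find all limit points of these ratios, in all directions at once. The ratios converge outside a countable dense set of directions, given by the jumps of a gamma process. In each exceptional direction the limit points are exactly the convex combinations of the two Busemann solutions. It follows that the Busemann process supplies every nontrivial extreme semi-infinite Gibbs measure and every extreme eternal solution. We also show that there are no nontrivial bi-infinite polymers, and that the continuum directed polymer has at most two extreme Gibbs measures in each direction.
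\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The O'Connell-Yor polymer \cite{OY} is a random path that climbs the integers by unit jumps in continuous time and is weighted by independent Brownian motions, one for each level. It belongs to the Kardar-Parisi-Zhang (KPZ) class, and its explicit stationary version makes it a good place to study infinite volume limits of directed polymers. These limits are governed by the ratios $Z_{\mx,\mv}/Z_{\my,\mv}$ of point-to-point partition functions as $\mv\to\infty$. The main theorem of Alberts, Rassoul-Agha and Simper \cite{ARS} says that if $\theta>0$ is fixed in advance, then the ratios converge almost surely along $\mv=(n,t_n)$ with $t_n/n\to\theta$. The limit is the exponential of a \emph{Busemann function}, and it defines a semi-infinite polymer. The null set depends on $\theta$. The theorem therefore does not cover directions selected by the environment, and it does not tell whether there are other infinite polymers.

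In this paper we describe all limits on a single event of probability one. One number decides everything: along any sequence $\mv\to\infty$, all the ratios converge as soon as the single ratio $Z_{(1,0),\mv}/Z_{(0,0),\mv}$ converges to some $r\in(0,\infty)$. As a function of the direction, suitably parametrized, the Busemann value of this ratio is a gamma process. Its range accounts for the extreme limits, and each of its jumps is filled by the convex combinations of the two solutions at the ends of the jump. From this we classify the nonnegative eternal solutions of the semi-discrete stochastic heat equation, the semi-infinite Gibbs measures, and the bi-infinite Gibbs measures.

Much of the theory of Busemann functions in all directions has been developed in neighboring models. Busemann processes were constructed for lattice polymers in \cite{JR} and for the KPZ equation in \cite{JRSkpz}. Their jumps were shown to be dense for the log-gamma polymer in \cite{BFS}, for Brownian last passage percolation in \cite{SS}, and for the KPZ equation in \cite{GRSS}; the last paper also finds jointly invariant measures of the O'Connell-Yor polymer. At a jump one gets two Gibbs measures with the same direction, and any others lie between them. At zero temperature nothing new lies in between. This was proved for exponential last passage percolation in \cite{Cou,JRSgeo} and for the directed landscape in \cite{Bus}, and the eternal solutions and Martin boundary of the landscape were then classified in \cite{BhBS,RS}. The same is expected at positive temperature, but Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite[Section 1]{JRS26} record the question as open even for exactly solvable models. We answer it for the O'Connell-Yor polymer and, direction by direction, for the continuum polymer.

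The proof has three ingredients. The first is a Darboux transformation, which removes the Busemann solution with a given parameter $a$ and turns every other solution into a solution in a new environment. By the Burke property the new environment is again Brownian. The second is a comparison lemma, which shows that a solution trapped between the parameters $a$ and $b$ is still trapped between them after the transformation. The third is that the gaps between these two bounds, before and after the transformation, are \emph{independent} $\Gam(b-a)$ variables. A third extreme solution in an exceptional direction would keep both gaps open as $b-a\to0$, and a first moment bound excludes this in all directions at once.

Several of the tools have precedents. Darboux transformations are classical and appear for the stochastic heat equation in \cite{OW}; ours is a differential form of the queueing maps behind the intertwinings of \cite{BFS,GRSS}. The gamma process is the counterpart of the single-edge Busemann process of \cite{BFS}, and Lemma \ref{lem:indep}(a) is a version of the independence property of Shen \cite{Shen}. The two-sided random walk bound that rules out bi-infinite paths follows an idea of \cite{BaBS,BS}. We prove all of these in the form needed. For the O'Connell-Yor polymer the only results we quote are the Burke property and the fixed-direction results of \cite{ARS}.

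Section \ref{sec:main} states the main results, Theorems \ref{thm:main} and \ref{thm:gibbs}, and constructs the Busemann process. Section \ref{sec:proofs} proves them, with Theorem \ref{thm:rigid} as the central step. Section \ref{sec:kpz} treats the continuum polymer. An appendix converts the Burke property into the form we use.

\medskip
\noindent\textbf{Notation.} Points $\mx=(m,s)\in\Z\times\R$ consist of a level and a time, are ordered componentwise, and $\mo=(0,0)$. For a function $h$ on $\Z\times\R$ we write $h(\mx)$, $h(m,s)$ or $h_m(s)$. We let $\N=\{1,2,\dots\}$ and let $\D$ be the set of positive dyadic rationals. The digamma function $\Psi_0$ is strictly increasing, and the trigamma function $\Psi_1=\Psi_0'$ extends to a decreasing bijection of $[0,\infty]$. A $\Gam(c)$ variable $G$ has density $x^{c-1}e^{-x}/\Gamma(c)$, so that $\E G=c$ and $\E\log G=\Psi_0(c)$. A \emph{gamma process} starts at $0$, is right-continuous, and has independent increments with law $\Gam(b-a)$ over $(a,b]$. Almost surely it increases strictly to $\infty$ and has a countable dense set of jumps.

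\section{The Model and Main Results}\label{sec:main}

An \emph{environment} is a sequence $\mB=(B_m)_{m\in\Z}$ of continuous functions on $\R$. Only the increments $B_m(s,t)=B_m(t)-B_m(s)$ will matter. We call $\mB$ a \emph{Brownian field} if these are the increments of independent two-sided standard Brownian motions. A \emph{path} is a nondecreasing c\`adl\`ag function with values in $\Z$ and jumps of size one.

\begin{definition}
For $m\le n$ and $s\le t$ the partition function is
\[
Z_{(m,s),(n,t)}=\int_{s=s_{m-1}<s_m<\dots<s_n=t}e^{\sum_{k=m}^nB_k(s_{k-1},s_k)}\,ds_m\cdots ds_{n-1},
\]
read as $e^{B_m(s,t)}$ when $m=n$. We set $Z_{\mx,\mv}=0$ unless $\mx\le\mv$. The polymer measure $Q_{\mx,\mv}$ is the law of the path from $\mx$ to $\mv$ whose jump times have the normalized integrand as density. For $\mv\in\N\times(0,\infty)$ the \emph{Martin kernel} is $K^{\mv}(\mx)=Z_{\mx,\mv}/Z_{\mo,\mv}$.
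\end{definition}

\begin{definition}
An \emph{eternal solution} is a function $h$ on $\Z\times\R$ such that each $e^{B_m}h_m$ is continuously differentiable and
\begin{equation}\label{eq:she}
(e^{B_m}h_m)'=-e^{B_m}h_{m+1},\qquad m\in\Z.
\end{equation}
If $h>0$, its \emph{rates} are the functions $\rho^h_m=h_{m+1}/h_m$.
\end{definition}

Equation \eqref{eq:she} is the semi-discrete stochastic heat equation, run backward in time. The kernel $K^{(n,t)}$ solves it at times before $t$. The rates determine a positive solution up to a constant factor, because $(B_m+\log h_m)'=-\rho^h_m$.

\begin{definition}
A \emph{Gibbs measure rooted at} $\mx=(m,s)$ is a law on paths $X:[s,\infty)\to\Z$ with $X(s)=m$ such that for each $T>s$, given $X|_{[T,\infty)}$, the path $X|_{[s,T]}$ has law $Q_{\mx,(X(T),T)}$. A \emph{bi-infinite Gibbs measure} is a law on paths $X:\R\to\Z$ such that for all $S<T$, given $X$ outside $(S,T)$, the path $X|_{[S,T]}$ has law $Q_{(X(S),S),(X(T),T)}$.
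\end{definition}

We will see in Lemma \ref{lem:comparison} that, almost surely, every nonnegative eternal solution satisfies $h(\mx)=\sum_nZ_{\mx,(n,T)}h_n(T)$ for $T>s$. So if $h(\mx)>0$ there is a unique Gibbs measure $Q^h_\mx$ rooted at $\mx$ with
\begin{equation}\label{eq:Qh}
Q^h_\mx(X(T)=n)=Z_{\mx,(n,T)}\,h_n(T)/h(\mx).
\end{equation}
It is the Markov chain that jumps at rate $\rho^h_{X(u)}(u)$ at time $u$.

We index directions by $\lambda=\Psi_1^{-1}(\theta)$. For $\mv=(n,t)$ with $t>0$ put $\lambda(\mv)=\Psi_1^{-1}(t/n)$ if $n\ge1$, and $\lambda(\mv)=0$ otherwise. Section \ref{sec:process} constructs the \emph{Busemann process}: positive eternal solutions $h^{\lambda-}$ and $h^{\lambda+}$, for all $\lambda>0$, which equal $1$ at $\mo$ and are the left and right limits of the fixed-direction limits of \cite{ARS}. Set
\[
\gamma(\lambda\pm)=h^{\lambda\pm}(1,0),\qquad I_\lambda=[\gamma(\lambda-),\gamma(\lambda+)],\qquad I_0=\{0\},\qquad I_\infty=\{\infty\}.
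\]

\begin{theorem}\label{thm:main}
Let $\mB$ be a Brownian field. Then $\lambda\mapsto\gamma(\lambda+)$ is a gamma process with left limits $\gamma(\lambda-)$. Let $\Lambda$ be its set of jumps. The following hold on one event of probability one.
\begin{enumerate}
\item[(a)] $h^{\lambda-}\ne h^{\lambda+}$ if and only if $\lambda\in\Lambda$. Each $r\in(0,\infty)$ lies in exactly one $I_\lambda$, and exactly one convex combination $H^r$ of $h^{\lambda-}$ and $h^{\lambda+}$ has $H^r(1,0)=r$.
\item[(b)] Let $\mv_j=(n_j,t_j)\in\N\times(0,\infty)$ be any sequence with $n_j+t_j\to\infty$, and put $r_j=K^{\mv_j}(1,0)$. For $\lambda\in[0,\infty]$, we have $\lambda(\mv_j)\to\lambda$ if and only if all limit points of $(r_j)$ lie in $I_\lambda$. If $r_j\to r\in(0,\infty)$, then
\[
\lim_{j\to\infty}\frac{Z_{\mx,\mv_j}}{Z_{\my,\mv_j}}=\frac{H^r(\mx)}{H^r(\my)}
\]
locally uniformly in $\mx,\my\in\Z\times\R$, and for every $\mx$ the measures $Q_{\mx,\mv_j}$ converge to $Q^r_\mx:=Q^{H^r}_\mx$ in total variation on bounded time intervals.
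\item[(c)] Every $r\in(0,\infty)$ arises in {\rm(b)} from a sequence of the form $(n,t_n)$.
\end{enumerate}
In particular, for every $\lambda>0$, the limit points of $K^{(n,t_n)}$ over all sequences with $t_n/n\to\Psi_1(\lambda)$ are exactly the functions $(1-p)h^{\lambda-}+p\,h^{\lambda+}$, $0\le p\le1$.
\end{theorem}

Let $\cR=\{\gamma(\lambda\pm):\lambda>0\}$, so that the $H^r$ with $r\in\cR$ are the solutions $h^{\lambda\pm}$. Let $Q^0_\mx$ be the point mass on the constant path.

\begin{theorem}\label{thm:gibbs}
For a Brownian field the following hold with probability one.
\begin{enumerate}
\item[(a)] Every nonnegative eternal solution equals $\int H^r\,\nu(dr)$ for a unique finite measure $\nu$ on $\cR$.
\item[(b)] For every $\mx$, the extreme Gibbs measures rooted at $\mx$ are exactly the $Q^r_\mx$ with $r\in\cR\cup\{0\}$. They are mutually singular, and every Gibbs measure rooted at $\mx$ is a unique mixture of them. If $r=\gamma(\lambda\pm)$, then $T/X(T)\to\Psi_1(\lambda)$ almost surely under $Q^r_\mx$.
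\item[(c)] Every bi-infinite Gibbs measure is carried by the constant paths.
\end{enumerate}
\end{theorem}

\begin{remark}
Apart from the two axis directions, the Martin boundary is thus parametrized by $(0,\infty)$, and its minimal part is the closed range of a gamma process. A fixed $\lambda$ is almost surely outside $\Lambda$. In that case Theorem \ref{thm:main} reduces to \cite[Theorem 2.5]{ARS}, whose Busemann function with velocity $\Psi_1(\lambda)$ is $\log h^{\lambda\pm}(\mx)-\log h^{\lambda\pm}(\my)$. For $\lambda\in\Lambda$ we do not determine which points of the segment are limit points along the particular sequence $t_n=n\Psi_1(\lambda)$.
\end{remark}

\subsection{Fixed Directions and the Burke Property}\label{sec:fixed}

We begin with a compactness observation. Suppose $g^j\ge0$ solves \eqref{eq:she} before time $t_j\to\infty$, and that $(g^j)$ is bounded at each point of $\Z\times\Q$. The functions $e^{B_m}g^j_m$ are nonincreasing, hence bounded on compact sets uniformly in $j$, and by \eqref{eq:she} so are their derivatives. Thus $(g^j)$ is relatively compact for locally uniform convergence, and its limit points are eternal solutions.

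Fix $c>0$ and a Brownian field. By \cite[Theorem 2.5]{ARS}, for each $\mx$ the kernel $K^{(n,t_n)}(\mx)$ converges almost surely to a limit in $(0,\infty)$ when $t_n/n\to\Psi_1(c)$, and the limit does not depend on $(t_n)$. By the observation above, $K^{(n,n\Psi_1(c))}$ almost surely converges locally uniformly to a positive eternal solution $h^c$. Write $\rho^c$ for its rates. They commute with shifts of the environment, and $\rho^c_m(s)$ depends only on the increments of $(B_k)_{k\ge m}$ on $[s,\infty)$.

\begin{proposition}[Burke property, \cite{OY,SV,ARS}]\label{prop:burke}
The environment
\[
\Phi_c\mB=(B_m-\log\rho^c_m)_{m\in\Z}
\]
is a Brownian field. The variables $\rho^c_m(0)$, $m\in\Z$, are iid $\Gam(c)$, and they are independent of the increments of $\Phi_c\mB$ on $[0,\infty)$.
\end{proposition}

The appendix derives this formulation from the published one.

\subsection{The Busemann Process}\label{sec:process}

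For $\mv=(n,t)$, $m\le n$ and $s<t$ let $\rho^\mv_m(s)=Z_{(m+1,s),\mv}/Z_{(m,s),\mv}$. The following monotonicity is standard.

\begin{lemma}\label{lem:mono}
If $n\ge n'$ and $t\le t'$, then $\rho^{(n,t)}_m(s)\ge\rho^{(n',t')}_m(s)$ for all $m\le n'$ and $s<t$.
\end{lemma}

\begin{proof}
For $m=n'$ the right side is zero. For $m<n$ and $\mv=(n,t)$, decomposing according to the first jump gives
\[
\frac1{\rho^\mv_m(s)}=\int_s^t\exp\Bigl\{B_m(s,u)-B_{m+1}(s,u)-\int_s^u\rho^\mv_{m+1}\Bigr\}\,du .
\]
The claim follows by downward induction on $m$.
\end{proof}

In particular $\rho^c$ is nondecreasing in $c\in\D$. Call an environment \emph{regular} if:
\begin{enumerate}
\item[(R1)] $\int_0^\infty e^{B_m-B_{m+1}}=\infty$ for every $m$;
\item[(R2)] for $c\in\D$, $K^{(n,n\Psi_1(c))}$ converges locally uniformly to a positive eternal solution $h^c$;
\item[(R3)] for $c\in\D$ and $s\in\Q$, $m^{-1}\log h^c_m(s)\to\Psi_0(c)$ as $m\to\pm\infty$;
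\item[(R4)] for $m\in\Z$ and $s\in\Q$, the map $c\mapsto\rho^c_m(s)$ is continuous on $\D$, and it tends to $0$ as $c\to0$ and to $\infty$ as $c\to\infty$.
\end{enumerate}
A Brownian field is almost surely regular. Indeed (R1) is recurrence, (R3) is the law of large numbers, and (R4) follows from monotonicity and $\rho^c_m(s)\sim\Gam(c)$. By Proposition \ref{prop:burke}, all the environments $\Phi_a\mB$, $a\in\D$, are almost surely regular as well.

In a regular environment and for $a\le b$ in $\D$, let $\cH[a,b]$ be the set of positive eternal solutions $g$ with $g(\mo)=1$ and $\rho^a\le\rho^g\le\rho^b$. Bounds on the rates give upper and positive lower bounds on $g$ at each point, so this set is compact. As $c\in\D$ increases or decreases strictly to $\lambda>0$, the rates $\rho^c$ converge monotonically. Hence $h^c$ converges locally uniformly, and we call the two limits $h^{\lambda-}$ and $h^{\lambda+}$ and their rates $\rho^{\lambda\pm}$. By (R4), $h^{c-}=h^c=h^{c+}$ for $c\in\D$. Finally put
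\[
\cH_\lambda=\bigcap_{a<\lambda<b}\cH[a,b].
\]
This is the set of normalized positive eternal solutions with $\rho^{\lambda-}\le\rho^g\le\rho^{\lambda+}$.

\begin{lemma}\label{lem:sandwich}
In a regular environment, let $\mv_j=(n_j,t_j)$ satisfy $t_j>0$, $n_j+t_j\to\infty$ and $\lambda(\mv_j)\to\lambda$. If $0<\lambda<\infty$, then $(K^{\mv_j})$ is relatively compact and its limit points lie in $\cH_\lambda$. Otherwise, for each $(m,s)\in\Z\times\Q$ there are $\epsilon_j\to0$ such that for large $j$
\[
Z_{(m+1,s),\mv_j}\le\epsilon_jZ_{(m,s),\mv_j}\ \text{ if }\lambda=0,\qquad Z_{(m,s),\mv_j}\le\epsilon_jZ_{(m+1,s),\mv_j}\ \text{ if }\lambda=\infty.
\]
\end{lemma}

\begin{proof}
Let $c\in\D$. If $c<\lambda$, Lemma \ref{lem:mono} eventually bounds $\rho^{\mv_j}$ from below by the rates of the endpoint $(n_j,n_j\Psi_1(c))$. If $c>\lambda$, it bounds $\rho^{\mv_j}$ from above by the rates of $(n_j',n_j'\Psi_1(c))$, where $n'_j=\lfloor t_j/\Psi_1(c)\rfloor$. These bounds converge locally uniformly to $\rho^c$. Now use compactness for the first claim and (R4) for the others. Where $\rho^{\mv_j}_m(s)$ is undefined, the left side of the claimed inequality is zero.
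\end{proof}

\section{Limits in All Directions}\label{sec:proofs}

Lemma \ref{lem:sandwich} traps every limit point between two Busemann solutions. The next theorem says that only their mixtures fit in the trap.

\begin{theorem}\label{thm:rigid}
For a Brownian field, $\lambda\mapsto\gamma(\lambda+)$ is a gamma process. With probability one, for every $\lambda>0$, either $h^{\lambda-}=h^{\lambda+}$ or $\rho^{\lambda-}<\rho^{\lambda+}$ everywhere, and
\[
\cH_\lambda=\{(1-p)h^{\lambda-}+p\,h^{\lambda+}:0\le p\le1\}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:rigid}]
A gamma process increases strictly from $0$ to $\infty$, so the sets $I_\lambda$ partition $[0,\infty]$. Since $\gamma(\lambda\pm)=\rho^{\lambda\pm}_0(0)$, part (a) follows.

For (b), consider any subsequence along which $\lambda(\mv_j)$ converges, say to $\lambda'$. By Lemma \ref{lem:sandwich}, the limit points of $r_j$ along it lie in $I_{\lambda'}$. These sets are disjoint, which proves the equivalence. If $r_j\to r\in I_\lambda$ with $0<\lambda<\infty$, then every limit point of $K^{\mv_j}$ lies in $\cH_\lambda$ and takes the value $r$ at $(1,0)$. It therefore equals $H^r$. Up to time $T$ the measure $Q_{\mx,\mv_j}$ is the mixture of the $Q_{\mx,(n,T)}$ with weights $Z_{\mx,(n,T)}K^{\mv_j}(n,T)/K^{\mv_j}(\mx)$. These weights converge to those in \eqref{eq:Qh}, which sum to one by Lemma \ref{lem:comparison} below. Scheff\'e's lemma gives convergence in total variation.

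For (c), choose $a,b\in\D$ with $\rho^a_0(0)<r<\rho^b_0(0)$. For large $n$ the continuous function $t\mapsto K^{(n,t)}(1,0)$ exceeds $r$ at $n\Psi_1(b)$ and is less than $r$ at $n\Psi_1(a)$. So it equals $r$ at some $t_n$.
\end{proof}

\subsection{A Comparison Lemma for Eternal Solutions}

The next lemma converts growth bounds at infinity into pointwise bounds on rates.

\begin{lemma}\label{lem:comparison}
Let $h\ge0$ be an eternal solution in a regular environment.
\begin{enumerate}
\item[(a)] We have $e^{B_m(s)}h_m(s)\to0$ as $s\to\infty$, and for $N\ge m$ and $T>s$,
\begin{equation}\label{eq:propagate}
h_m(s)=\int_s^\infty Z_{(m,s),(N,u)}h_{N+1}(u)\,du=\sum_nZ_{(m,s),(n,T)}h_n(T).
\end{equation}
\item[(b)] Let $c\in\D$ and $s\in\R$. If $h_m(s)/h^c_m(s)\to0$ as $m\to+\infty$, then $h_{m+1}(s)\le\rho^c_m(s)h_m(s)$ for all $m$. If the ratio tends to $0$ as $m\to-\infty$, the reverse inequality holds for all $m$.
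\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^{B_m}h_m$ decreases to some $\ell\ge0$, and \eqref{eq:she} gives $e^{B_{m-1}(0)}h_{m-1}(0)\ge\ell\int_0^\infty e^{B_{m-1}-B_m}$. By (R1), $\ell=0$. Hence $h_m(s)=\int_s^\infty e^{B_m(s,u)}h_{m+1}(u)\,du$, and iteration gives the first identity in \eqref{eq:propagate}.

Split that integral as $f^N_m(s)+g^N_m(s)$, where $f^N$ collects $u<N\Psi_1(c)$ and $g^N$ the rest. With $\mv=(N,N\Psi_1(c))$ and $N$ large, Lemma \ref{lem:mono} gives
\begin{equation}\label{eq:split}
f^N_{m+1}(s)\ge\rho^\mv_m(s)f^N_m(s),\qquad g^N_{m+1}(s)\le\rho^\mv_m(s)g^N_m(s).
\end{equation}
Iterate $L$ times, bound $f^N$ and $g^N$ by $h$, and use (R2). This yields
\begin{equation}\label{eq:tails}
\limsup_{N\to\infty}\frac{f^N_m(s)}{h^c_m(s)}\le\frac{h_{m+L}(s)}{h^c_{m+L}(s)},\qquad
\limsup_{N\to\infty}\frac{g^N_m(s)}{h^c_m(s)}\le\frac{h_{m-L}(s)}{h^c_{m-L}(s)}.
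\end{equation}
Under the first hypothesis of (b) we get $f^N_m(s)\to0$ for all $m$. Then $g^N_m(s)\to h_m(s)$, and the conclusion follows from \eqref{eq:split}. The second case is symmetric.

It remains to prove the second identity in \eqref{eq:propagate}. Integrating \eqref{eq:she} repeatedly up to time $T$ gives
\[
h_m(s)=\sum_{n\le N}Z_{(m,s),(n,T)}h_n(T)+R_N(s),\qquad R_N(s)=\int_s^TZ_{(m,s),(N,u)}h_{N+1}(u)\,du.
\]
For large $N$ we have $R_N(s)\le f^N_m(s)$. By \eqref{eq:tails} with $L=1$, $\limsup_N R_N(s)\le h_{m+1}(s)/\rho^c_m(s)$ for every $c\in\D$. By (R4), $R_N(s)\to0$ for rational $s$. Since $e^{B_m}R_N$ is nonincreasing, this holds for all $s<T$.
\end{proof}

\begin{remark}\label{rk:quadrant}
The two identities \eqref{eq:propagate} recover $h$ from its values on any quadrant $\{m\ge m_0,\ s>s_0\}$: the second extends it to earlier times and the first to lower levels. By Tonelli's theorem they also hold for mixtures of nonnegative eternal solutions, even if these are not known to be finite. So two such mixtures that agree on a quadrant agree everywhere.
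\end{remark}

\subsection{The Darboux Transformation}

\begin{lemma}\label{lem:darboux}
In any environment, let $f>0$ and $g$ be eternal solutions. Then
\[
(\cD^fg)_m=g_{m+1}-\rho^f_m\,g_m
\]
is an eternal solution in the environment $\tilde B_m=B_m-\log\rho^f_m$.
\end{lemma}

\begin{proof}
Write $\rho=\rho^f$, $u_m=g_m/f_m$ and $d_m=u_{m+1}-u_m$. By \eqref{eq:she}, $u_m'=-\rho_md_m$, and so $d_m'=\rho_md_m-\rho_{m+1}d_{m+1}$. For $k=\cD^fg$ we have $k_m=f_{m+1}d_m$ and $e^{\tilde B_m}k_m=e^{B_m}f_md_m$. Since $(e^{B_m}f_m)'=-\rho_me^{B_m}f_m$,
\[
(e^{\tilde B_m}k_m)'=-e^{B_m}f_m\rho_{m+1}d_{m+1}=-e^{\tilde B_m}f_{m+2}d_{m+1}=-e^{\tilde B_m}k_{m+1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:strict}
In a regular environment, let $f$ and $g$ be positive eternal solutions with $\rho^f\le\rho^g$. Then either $g/f$ is constant or $\rho^f<\rho^g$ everywhere.
\end{lemma}

\begin{proof}
Suppose that $k=\cD^fg\ge0$ vanishes at $(m_0,s_0)$. The function $e^{\tilde B_{m_0}}k_{m_0}$ is nonnegative and nonincreasing, so it vanishes on $[s_0,\infty)$. Differentiating repeatedly shows that $k$ vanishes on the quadrant above $(m_0,s_0)$. There $f$ and $g$ have the same rates and hence are proportional. Apply Remark \ref{rk:quadrant}.
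\end{proof}

Given $a\in\D$, we write $\trho^{\,c}$ for the rates $\rho^c$ computed in the environment $\Phi_a\mB$.

\begin{lemma}\label{lem:transfer}
Let $\mB$ and $\Phi_a\mB$ be regular. Let $c\le b$ be in $\D$, with $a\le c$ or $a\ge b$. If $g\in\cH[c,b]$ and $k=|\cD^{h^a}g|$, then
\[
\trho^{\,c}_m(s)\,k_m(s)\le k_{m+1}(s)\le\trho^{\,b}_m(s)\,k_m(s),\qquad(m,s)\in\Z\times\Q.
\]
\end{lemma}

\begin{proof}
The function $\cD^{h^a}g=(\rho^g-\rho^a)g$ does not change sign, so $k$ is a nonnegative eternal solution for $\Phi_a\mB$. We have $k\le\rho^{a\vee b}g$, and $\log\rho^{a\vee b}_m(s)=o(|m|)$ by (R3). As $\rho^c\le\rho^g\le\rho^b$, another use of (R3) gives
\[
k_m(s)\le e^{m\Psi_0(b)+o(m)}\quad(m\to+\infty),\qquad k_m(s)\le e^{m\Psi_0(c)+o(|m|)}\quad(m\to-\infty).
\]
Now work in $\Phi_a\mB$. By (R3) the first hypothesis of Lemma \ref{lem:comparison}(b) holds for each parameter $b'>b$, and the second for each $c'<c$. Let $b'\downarrow b$ and $c'\uparrow c$, using (R4).
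\end{proof}

\subsection{Independence of the Two Gaps}

In this subsection $\mB$ is a Brownian field, all parameters lie in $\D$, and all rates are evaluated at time $0$. Fix $a$. The variables $\trho^{\,c}_m$ depend only on the increments of $\Phi_a\mB$ on $[0,\infty)$. So by Proposition \ref{prop:burke},
\begin{equation}\label{eq:burke}
\text{the iid sequence }(\rho^a_m)_m\text{ is independent of the whole family }(\trho^{\,c}_m)_{c,m}.
\end{equation}
For $c\ne a$ let $\Delta^c_m=|\rho^c_m-\rho^a_m|$. This is positive by Lemma \ref{lem:strict} and (R3). Lemma \ref{lem:transfer} with $b=c$ and $g=h^c$ gives $\Delta^c_{m+1}\rho^c_m=\trho^{\,c}_m\Delta^c_m$. Substituting $\rho^c_m=\rho^a_m\pm\Delta^c_m$, we get
\[
\frac1{\Delta^c_{m+1}}=\frac1{\trho^{\,c}_m}\Bigl(1+\frac{\rho^a_m}{\Delta^c_m}\Bigr)\quad(c>a),\qquad
\frac1{\Delta^c_m}=\frac1{\rho^a_m}\Bigl(1+\frac{\trho^{\,c}_m}{\Delta^c_{m+1}}\Bigr)\quad(c<a).
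\]
Iterate these. The remainder after $i$ steps is $1/\Delta^c_{m\mp i}$, whose law does not depend on $i$, times a product of $i$ iid factors whose logarithm has mean $-|\Psi_0(c)-\Psi_0(a)|$. It tends to zero in probability. Hence almost surely, with empty products equal to one,
\begin{align}
\frac1{\Delta^c_m}&=\sum_{i\ge1}\frac{\rho^a_{m-1}\cdots\rho^a_{m-i+1}}{\trho^{\,c}_{m-1}\cdots\trho^{\,c}_{m-i}}\qquad(c>a),\label{eq:past}\\
\frac1{\Delta^c_m}&=\sum_{i\ge0}\frac{\trho^{\,c}_m\cdots\trho^{\,c}_{m+i-1}}{\rho^a_m\cdots\rho^a_{m+i}}\qquad(c<a).\label{eq:future}
\end{align}
The first series uses only levels below $m$, and the second only levels from $m$ upward.

\begin{lemma}\label{lem:indep}
Let $a<b$ be in $\D$.
\begin{enumerate}
\item[(a)] The families $(\rho^c_j:c\le a,\,j\ge0)$ and $(\rho^c_j:c\ge a,\,j<0)$ are independent.
\item[(b)] The gap $\rho^b_0-\rho^a_0$ has law $\Gam(b-a)$ and is independent of $(\rho^c_0:c\le a)$.
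\item[(c)] The gaps $\rho^b_0-\rho^a_0$ and $\trho^{\,b}_0-\trho^{\,a}_0$ are independent $\Gam(b-a)$ variables.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We show by induction on $|C|$ that $(\rho^c_j)_{c\in C,\,j\ge0}$ and $(\rho^c_j)_{c\in C',\,j<0}$ are independent for all finite sets $C,C'\subset\D$ with $\max C\le\min C'$. There is nothing to prove if $C$ is empty. Otherwise use the transformation with $a=\max C$. By \eqref{eq:future} the first family is a function of $(\rho^a_j)_{j\ge0}$ and $(\trho^{\,c}_j)_{c\in C\setminus\{a\},\,j\ge0}$. By \eqref{eq:past} the second is a function of $(\rho^a_j)_{j<0}$ and $(\trho^{\,c}_j)_{c\in C'\setminus\{a\},\,j<0}$. These four blocks are mutually independent, by \eqref{eq:burke} and the induction hypothesis for the Brownian field $\Phi_a\mB$.

(b) The family $(\rho^c_0)_{c\le a}$ is a function of $(\rho^a_j,\trho^{\,c}_j)_{c<a,\,j\ge0}$, and $\Delta^b_0$ is a function of $(\rho^a_j,\trho^{\,b}_j)_{j<0}$. These are independent by \eqref{eq:burke} and by (a) for $\Phi_a\mB$. The law of $\Delta^b_0$ is found by taking Laplace transforms in $\rho^b_0=\rho^a_0+\Delta^b_0$.

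(c) Apply (a) to $\Phi_a\mB$, now splitting at the parameter $b$. It shows that $\trho^{\,b}_0-\trho^{\,a}_0$ is independent of $(\trho^{\,b}_j)_{j<0}$. By \eqref{eq:burke} it is then independent of $(\rho^a_j,\trho^{\,b}_j)_{j<0}$, which determines $\Delta^b_0$. The laws are given by (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

For $\lambda\in\R$ write $a_n=2^{-n}\lfloor2^n\lambda\rfloor$ and $b_n=a_n+2^{-n}$. We use the following observation three times.

\begin{lemma}\label{lem:dyadic}
Let $Y(a,b)\ge0$ be random variables indexed by the dyadic intervals $[a,b]$ of length at most one in an open interval $J$. If $\E Y(a,b)\le C(b-a)^2$, then almost surely $Y(a_n,b_n)\to0$ for all $\lambda\in J$.
\end{lemma}

\begin{proof}
The sum of $Y(a,b)$ over all these intervals inside $[-L,L]$ has mean at most $2CL\sum_n2^{-n}$. So it is almost surely finite for every $L\in\N$.
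\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Lemma \ref{lem:indep}(b) and right-continuity identify the gamma process. The dichotomy is Lemma \ref{lem:strict}. The set $\cH_\lambda$ is convex, since it is defined by linear inequalities, so it contains the segment.

By Lemma \ref{lem:indep}(c) and shift invariance, for each $(m,s)\in\Z\times\Q$ the product
\[
Y(a,b)=\bigl(\rho^b_m(s)-\rho^a_m(s)\bigr)\bigl(\trho^{\,b}_m(s)-\trho^{\,a}_m(s)\bigr)
\]
has mean $(b-a)^2$. We work on the event where $\mB$ and all $\Phi_a\mB$ are regular and the conclusion of Lemma \ref{lem:dyadic} holds for all these $(m,s)$.

Let $g\in\cH_\lambda$. If $h^{\lambda-}=h^{\lambda+}$, then $g$ has the same rates as this solution and equals it. Otherwise $\lambda\notin\D$, so $a_n<\lambda<b_n$. The first factor of $Y(a_n,b_n)$ is at least $\rho^{\lambda+}_m(s)-\rho^{\lambda-}_m(s)>0$. Therefore
\begin{equation}\label{eq:close}
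\trho^{\,b_n}_m(s)-\trho^{\,a_n}_m(s)\to0,\qquad(m,s)\in\Z\times\Q,
\end{equation}
where the tilde refers to $\Phi_{a_n}\mB$.

Apply Lemma \ref{lem:transfer}, with $a=c=a_n$ and $b=b_n$, to both $h^{\lambda+}$ and $g$. As $n\to\infty$ their transforms converge pointwise to
\[
k^+=\cD^{h^{\lambda-}}h^{\lambda+}>0\qquad\text{and}\qquad k=\cD^{h^{\lambda-}}g.
\]
The inequalities for $h^{\lambda+}$ show that both terms in \eqref{eq:close} converge to $k^+_{m+1}(s)/k^+_m(s)$. The inequalities for $g$ then give $k_{m+1}(s)/k^+_{m+1}(s)=k_m(s)/k^+_m(s)$ for all $m$. Call this common value $\beta(s)$. The sequence $\phi_m=g_m(s)-\beta(s)h^{\lambda+}_m(s)$ satisfies $\phi_{m+1}=\rho^{\lambda-}_m(s)\phi_m$. Hence for each rational $s$ there is a number $\alpha(s)$ with
\[
g(\cdot,s)=\alpha(s)\,h^{\lambda-}(\cdot,s)+\beta(s)\,h^{\lambda+}(\cdot,s).
\]
By \eqref{eq:propagate} the same identity, with the same coefficients, holds at all earlier times. At each time the sequences $h^{\lambda-}$ and $h^{\lambda+}$ are linearly independent, so $\alpha$ and $\beta$ do not depend on $s$. Evaluating at $\mo$ gives $\alpha+\beta=1$, and $g(1,0)\in I_\lambda$ gives $0\le\beta\le1$.
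\end{proof}

\subsection{Proof of Theorem \ref{thm:gibbs}: Semi-infinite Polymers and Eternal Solutions}

Let $Q$ be a Gibbs measure rooted at $\mx=(m,s)$. For $T\in\N$ with $T>s$ put $\mv_T=(X(T),T)$ and $r_T=K^{\mv_T}(1,0)$, with $r_T=0$ if $X(T)\le0$. Let $\mathcal T$ be the tail $\sigma$-field of the path. By backward martingale convergence, for $Q$-almost every path, all $n$ and all rational $S>s$,
\[
\frac{Z_{\mx,(n,S)}Z_{(n,S),\mv_T}}{Z_{\mx,\mv_T}}\longrightarrow p(n,S):=Q(X(S)=n\mid\mathcal T),\qquad\sum_np(n,S)=1.
\]
Fix such a path and a subsequence along which $\lambda(\mv_T)\to\lambda$ and $r_T\to r$ in $[0,\infty]$. If $\lambda=\infty$, Lemma \ref{lem:sandwich} gives $p(n,S)=0$ for all $n$, which is impossible. If $\lambda=0$, it gives $r=0$ and $p(n,S)=0$ for $n>m$. In the remaining case Theorem \ref{thm:main}(b) applies. Thus $r<\infty$, and $p(n,S)=Q^r_\mx(X(S)=n)$ in every case.

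By \eqref{eq:Qh} and Remark \ref{rk:quadrant}, these marginals determine $r$. So the full sequence $r_T$ converges almost surely to some $r_\infty\in[0,\infty)$. A Gibbs measure is determined by its marginals at integer times, and therefore
\begin{equation}\label{eq:mixture}
Q=\int Q^r_\mx\,\mu(dr),
\end{equation}
where $\mu$ is the law of $r_\infty$. For $r\in I_\lambda$ the measure $Q^r_\mx$ is a convex combination of the two measures $Q^{\gamma(\lambda\pm)}_\mx$. Hence \eqref{eq:mixture} also holds with some $\mu$ carried by $\cR\cup\{0\}$.

Now let $h\ge0$ be an eternal solution with $h(\mx)>0$, and take any representation \eqref{eq:mixture} of $Q^h_\mx$. By Lemma \ref{lem:comparison}(a), $Q^h_\mx(X(T)=m)\to0$, so $\mu\{0\}=0$. Comparing marginals gives
\begin{equation}\label{eq:nu}
h=\int H^r\,\nu(dr),\qquad\nu(dr)=\frac{h(\mx)}{H^r(\mx)}\,\mu(dr),
\end{equation}
first on a quadrant and then everywhere, by Remark \ref{rk:quadrant}. The mass of $\nu$ is $h(\mo)$. This proves the existence of the representations in (a) and (b).

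Apply \eqref{eq:nu} to $h=h^{\lambda\pm}$, with $\mu$ the law of $r_\infty$. Let $\lambda<b<c$ with $b,c\in\D$. For $r>\rho^c_0(0)$ the rates of $H^r$ are at least $\rho^c$. Hence
\[
h^b_n(0)\ge h_n(0)\ge\nu\bigl((\rho^c_0(0),\infty)\bigr)\,h^c_n(0),\qquad n\ge0,
\]
and (R3) forces $\nu((\rho^c_0(0),\infty))=0$. In the same way, letting $n\to-\infty$ gives $\nu((0,\rho^c_0(0)))=0$ for $c<\lambda$. So $\nu$ is a probability measure on $I_\lambda$. Its mean $h(1,0)$ is an endpoint of $I_\lambda$, so it is a point mass. We have shown that
\[
Q^r_\mx(r_\infty=r)=1\qquad\text{for all }r\in\cR,
\]
and this is clear for $r=0$ from the first paragraph. The measures are therefore mutually singular, and any $\mu$ on $\cR\cup\{0\}$ satisfying \eqref{eq:mixture} must be the law of $r_\infty$. This gives uniqueness and extremality in (b). Any $\nu$ as in (a) yields such a $\mu$ through \eqref{eq:nu}, so $\nu$ is unique too. The law of large numbers follows from Theorem \ref{thm:main}(b) along integer times, and then for all times by monotonicity of the path. \qed

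\subsection{Proof of Theorem \ref{thm:gibbs}: Bi-infinite Polymers}

The reflected environment $\hat B_m(t)=-B_{-m}(-t)$ is a Brownian field, and $Z_{\mw,\mx}(\mB)=Z_{-\mx,-\mw}(\hat\mB)$. Write $\rho^c_j$ and $\hrho^c_j$ for the time zero rates of $\mB$ and $\hat\mB$. These two families are independent, because they depend on $\mB$ at positive and negative times respectively. For $a,b\in\D$ set
\[
V(a,b)=\sum_{i\ge1}\prod_{j=0}^{i-1}\frac{\rho^a_j}{\hrho^b_{-j-1}},\qquad
\hat V(a,b)=\sum_{i\ge1}\prod_{j=0}^{i-1}\frac{\hrho^a_j}{\rho^b_{-j-1}}.
\]
If $a>b$, both sums are infinite by (R3). If $a<b$, then $V/\rho^a_0$ and $\hat V/\hrho^a_0$ are independent by Lemma \ref{lem:indep}(a). Each has the law of the series \eqref{eq:past} with $c=b$, whose reciprocal is $\Gam(b-a)$. Thus $\rho^a_0\hrho^a_0/(V\hat V)$ has mean $(b-a)^2$, and by Lemma \ref{lem:dyadic}, almost surely,
\begin{equation}\label{eq:diverge}
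V(a_n,b_n)\,\hat V(a_n,b_n)\to\infty\qquad\text{for all }\lambda>0.
\end{equation}

Fix an environment for which this holds and $\mB,\hat\mB$ are regular. Let $Q$ be a bi-infinite Gibbs measure, and put $\mw_T=(X(-T),-T)$ and $\mv_T=(X(T),T)$ for $T\in\N$. For almost every path, all $m\le n$ and all rational $S\le S'$, the ratio
\begin{equation}\label{eq:two}
Z_{\mw_T,(m,S)}\,Z_{(m,S),(n,S')}\,Z_{(n,S'),\mv_T}\big/Z_{\mw_T,\mv_T}
\end{equation}
converges to the conditional probability of $\{X(S)=m,\,X(S')=n\}$ given the two-sided tail $\sigma$-field. These limits sum to one over $m\le n$. Pass to a subsequence with $\lambda(\mv_T)\to\lambda$ and $\lambda(-\mw_T)\to\hat\lambda$, and apply Lemma \ref{lem:sandwich} to $\mB$ and $\hat\mB$. If $\lambda$ or $\hat\lambda$ is infinite, all the limits with $S<S'$ vanish, which is impossible. If one of them is zero, the limits vanish for $m<n$, so the path is conditionally almost surely constant. It remains to exclude $\lambda,\hat\lambda\in(0,\infty)$.

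In that case let $p(m)$ be the limit of \eqref{eq:two} with $n=m$ and $S=S'=0$. For $a\le\lambda\le b$ and $\hat a\le\hat\lambda\le\hat b$ in $\D$, Lemma \ref{lem:sandwich} gives
\[
\frac{\rho^a_m}{\hrho^{\hat b}_{-m-1}}\,p(m)\le p(m+1)\le\frac{\rho^b_m}{\hrho^{\hat a}_{-m-1}}\,p(m),\qquad m\in\Z.
\]
Since $\sum_mp(m)=1$, it follows that $p(0)>0$ and that both $V(a,\hat b)$ and $\hat V(\hat a,b)$ are at most $1/p(0)$. If $\lambda\ne\hat\lambda$, we can choose $a>\hat b$ or $\hat a>b$, and one of the sums is infinite. If $\lambda=\hat\lambda$, we contradict \eqref{eq:diverge}. \qed

\section{Limits for the Continuum Polymer}\label{sec:kpz}

In this section we prove the corresponding rigidity for the stochastic heat equation $\partial_t\cZ=\frac12\partial_{yy}\cZ+\cZ W$, where $W$ is space-time white noise. Total positivity takes the place of the Darboux transformation. Let $\cZ(t,y|s,z)$ be the Green's function and put $K^{s,z}(t,y)=\cZ(t,y|s,z)/\cZ(0,0|s,z)$. We quote three facts.

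\begin{enumerate}
\item[(K1)] Almost surely $\cZ$ is positive and continuous on $\{s<t\}$, satisfies the Chapman-Kolmogorov equation, and has $\det[\cZ(t,y_i|s,z_j)]>0$ for all $s<t$ and all strictly increasing vectors $(y_i)$ and $(z_j)$ \cite{AJRS}; see also \cite{LW}.
\item[(K2)] The exponentials $F^{\lambda\pm}$, $\lambda\in\R$, of the Busemann process of \cite{JRSkpz} are positive continuous functions on $\R^2$ with $F^{\lambda\pm}(0,0)=1$ and $F^{\lambda\pm}(t,y)=\int\cZ(t,y|s,z)F^{\lambda\pm}(s,z)\,dz$ for $s<t$. The signs denote left and right limits in $\lambda$. For fixed $c$, almost surely, $F^{c-}=F^{c+}=:F^c$ is the locally uniform limit of $K^{s,z}$ as $s\to-\infty$ with $z/|s|\to c$.
\item[(K3)] Let $c<a<b$, and let $Y_1,Y_2,Y_3$ be independent two-sided Brownian motions from $0$ with drifts $c,a,b$. Put
\[
J(y)=\int_{-\infty}^ye^{Y_3-Y_2},\qquad A(y)=\int_{-\infty}^ye^{Y_2-Y_1},\qquad L(y)=\int_{-\infty}^ye^{Y_2-Y_1}J.
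\]
At time zero, $(F^a/F^c,\,F^b/F^c)$ has the law of $(A/A(0),\,L/L(0))$ \cite[Theorem 1.1 and Section 1.2]{GRSS}.
\end{enumerate}

A Gibbs measure rooted at the origin is now a law on continuous paths $X:(-\infty,0]\to\R$ under which, given $X|_{(-\infty,s]}$, the rest of the path is the point-to-point continuum polymer from $(s,X(s))$ to $(0,0)$. Its conditional density at time $t\in(s,0)$ is $\cZ(0,0|t,y)K^{s,X(s)}(t,y)$. The two \emph{Busemann measures} in direction $\lambda$ are the Gibbs measures with time $t$ densities $\cZ(0,0|t,y)F^{\lambda\pm}(t,y)$.

\begin{theorem}\label{thm:kpz}
With probability one the following hold for all $\lambda\in\R$. Every sequence with $s_j\to-\infty$ and $z_j/|s_j|\to\lambda$ has a subsequence along which $K^{s_j,z_j}$ converges pointwise on $\R^2$ to a convex combination of $F^{\lambda-}$ and $F^{\lambda+}$. Every Gibbs measure rooted at the origin under which $X(s)/|s|\to\lambda$ is a convex combination of the two Busemann measures.
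\end{theorem}

Fix $y_1<y_2<y_3$. For a function $U$ write $\delta_iU=U(y_{i+1})-U(y_i)$ and $\sigma(U)=\delta_2U/\delta_1U$. The next lemma replaces Lemma \ref{lem:indep}(c).

\begin{lemma}\label{lem:kpz}
Let $0<\epsilon\le1$, $c=a-\epsilon$ and $b=a+\epsilon$. At time zero put $U^a=F^a/F^c$ and $U^b=F^b/F^c$. Then both factors below are nonnegative, and with $C$ depending only on $y_3-y_1$,
\[
\E\Bigl[\Bigl(\frac{\sigma(U^b)}{\sigma(U^a)}-1\Bigr)\Bigl(\frac{U^b(y_3)}{U^b(y_1)}-1\Bigr)\Bigr]\le C\epsilon^2 .
\]
\end{lemma}

\begin{proof}
Use (K3). By stationarity of Brownian increments we may take $y_1=0$. Let $\xi=1/J(0)$ and $\eta=J(0)/L(0)$. By the Burke property, as explained at the end of the appendix, $\xi\sim\Gam(\epsilon)$, and on $(-\infty,0]$ the process $Y=Y_2+\log(J/J(0))$ is a Brownian motion with drift $b$ independent of $\xi$. Since $1/\eta=\int_{-\infty}^0e^{Y-Y_1}$, the variable $\eta$ is $\Gam(2\epsilon)$ and independent of $\xi$.

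The pair $(\xi,\eta)$ is independent of $M=\int_0^{y_3}e^{Y_3-Y_2}$ and $M'=\int_0^{y_3}e^{Y_2-Y_1}$, whose moments are bounded uniformly in $a$ and $\epsilon$. Because $dL=J\,dA$ and $J$ is increasing,
\[
1\le\frac{\sigma(L)}{\sigma(A)}\le\frac{J(y_3)}{J(0)}=1+\xi M,\qquad0\le\frac{L(y_3)}{L(0)}-1\le\eta M'(1+\xi M).
\]
Now use $\E\eta=2\epsilon$, $\E\xi=\epsilon$ and $\E\xi^2\le2\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kpz}]
We first work at time zero and write $F^\pm=F^{\lambda\pm}(0,\cdot)$. Take the event on which (K2) holds for all dyadic $c$ and Lemma \ref{lem:dyadic} applies to the products in Lemma \ref{lem:kpz} for all rational triples.

For dyadic $a<\lambda<b$ and large $j$, the $2\times2$ determinants in (K1) place the increments of $\log K^{s_j,z_j}(0,\cdot)$ between those for the endpoints $a|s_j|$ and $b|s_j|$. So the sequence is relatively compact, and for each limit point $G$ the functions $U=G/F^-$ and $F^+/G$ are nondecreasing. If $F^-=F^+$, then $G=F^-$. Otherwise $\lambda$ is not dyadic, and $U^+=F^+/F^-$ is nondecreasing and not constant.

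Let $c_n=a_n-2^{-n}$, so that $c_n<a_n<\lambda<b_n$. Pass to the limit in the $3\times3$ determinants of (K1) for the directions $(c_n,a_n,\lambda)$ and $(c_n,\lambda,b_n)$, and divide row $i$ by $F^{c_n}(y_i)$. For $U_n=G/F^{c_n}$ this gives
\[
\sigma(U^{a_n})\,\delta_1U_n\le\delta_2U_n\le\sigma(U^{b_n})\,\delta_1U_n.
\]
The same holds for $U_n=F^+/F^{c_n}$, since $F^+$ is a limit of $F^b$ with dyadic $b\downarrow\lambda$. If $U^+(y_3)>U^+(y_1)$, the second factor in Lemma \ref{lem:kpz} has a positive limit, so $\sigma(U^{b_n})/\sigma(U^{a_n})\to1$. Cross-multiplying the two pairs of inequalities and letting $n\to\infty$ yields
\[
\delta_2U\,\delta_1U^+=\delta_1U\,\delta_2U^+ .
\]
If $U^+(y_3)=U^+(y_1)$, both sides vanish. The identity thus holds for all rational triples, so $U$ is an affine function of $U^+$. That is, $G=(1-p)F^-+pF^+$, and the two monotonicity properties give $0\le p\le1$.

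By stationarity the same holds at every negative integer time $t$. Along a diagonal subsequence, for all such $t$, the functions $G_j=\cZ(t,\cdot|s_j,z_j)/\cZ(t,0|s_j,z_j)$ converge to a nonnegative combination of $F^{\lambda\pm}(t,\cdot)$. Define $G^a_j$ and $G^b_j$ likewise, with endpoints $a|s_j|$ and $b|s_j|$. Then $G_j\le G^a_j+G^b_j$ for large $j$. For $t'>t$, by (K1) and (K2), the integrals of $G^a_j$ and $G^b_j$ against $\cZ(t',y'|t,\cdot)$ converge to the integrals of their limits. By the generalized dominated convergence theorem the same is true of $G_j$. Hence $K^{s_j,z_j}\to(1-p_t)F^{\lambda-}+p_tF^{\lambda+}$ at all times after $t$, for some $p_t\in[0,1]$. Any limit point of $p_t$ as $t\to-\infty$ works on all of $\R^2$.

Finally consider a Gibbs measure with direction $\lambda$, and fix $t<0$. By the first part and Scheff\'e's lemma, the $L^1$ distance from the conditional density $\cZ(0,0|t,\cdot)K^{s,X(s)}(t,\cdot)$ to the segment between the two Busemann densities tends to zero almost surely as $s\to-\infty$. Averaging over $X(s)$ shows that the law of $X(t)$ lies on that segment. By the Gibbs property the law of $X|_{[t,0]}$ is the corresponding combination of the Busemann measures. Let $t\to-\infty$ and take a limit point of the weights.
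\end{proof}

\appendix
\section{The Form of the Burke Property}

Fix $c>0$ and independent two-sided Brownian motions $W_0,W_1,\dots$. Put $g_0=W_0$ and, for $N\ge1$,
\[
q_N(t)=\log\int_{-\infty}^te^{W_N(s,t)+g_{N-1}(s,t)-c(t-s)}\,ds,\qquad g_N=g_{N-1}-q_N,\qquad\check B_{N-1}=W_N-q_N,
\]
where two arguments denote an increment. The Burke property of \cite{OY,SV}, recalled in \cite[Theorem 2.11]{ARS}, includes these statements. Up to additive constants the $\check B_m$, $m\ge0$, are independent Brownian motions, and each $g_N$ is a Brownian motion. The variables $e^{-q_N(0)}$ are iid $\Gam(c)$. The variable $q_1(0)$ is independent of the increments of $\check B_0$ on $(-\infty,0]$.

\begin{proof}[Proof of Proposition \ref{prop:burke}]
Compute the rates on levels $m\ge0$ in the environment $\check\mB$. Theorem 3.1 of \cite{ARS} states that $\rho^a_0(0)\le e^{-q_1(0)}\le\rho^b_0(0)$ almost surely for $a<c<b$. The proof of Theorem 2.5 there shows that $\rho^a_0(0)\sim\Gam(a)$ for every $a$. Thus $e^{-q_1(0)}$ and $\rho^c_0(0)$ lie in a common interval of mean length $b-a$, and so they are almost surely equal.

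The construction is invariant in law under shifts of time. It is also invariant under upward shifts of level, since $g_m$ is a Brownian motion independent of $(W_N)_{N>m}$. Hence $\rho^c_m=e^{-q_{m+1}}$ for all $m\ge0$, and $(\Phi_c\check\mB)_m=W_{m+1}$. The variables $q_N(0)$ depend only on the increments of the $W_N$ on $(-\infty,0]$. This proves the proposition on the levels $m\ge0$. By shift invariance it holds on the levels $m\ge-M$ for every $M$, hence on $\Z$.
\end{proof}

For Lemma \ref{lem:kpz}, use the construction with parameter $\epsilon=b-a$, $W_0(y)=Y_2(y)-ay$ and $W_1(y)=by-Y_3(y)$. Then $q_1=\log J+Y_2-Y_3$ and $\check B_0(y)=by-Y_2(y)-\log J(y)$, which gives the two facts used there.

\end{document}
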